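\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\Sc}{\mathbb S}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dt}{d_\tau}
\newcommand{\gh}[1]{\|\nabla_h #1\|_h}

\title[Convergence of the immersed boundary method]{Maximum-norm convergence of the immersed boundary method for an elastic fiber in a Navier--Stokes fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Convergence is proved for Peskin's immersed boundary method applied to the fully coupled motion of a closed Hookean fiber in a two-dimensional periodic Stokes or Navier--Stokes fluid.
The scheme is fully discrete, and the markers may be arbitrarily dense relative to the grid.
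On every time interval where the exact solution is smooth, the error is $O(h|\log h|^2)$ in the maximum norm for the fiber and in the space-time $L^2$-norm for the velocity.
The proof compares the computed velocity with the flow generated by a force placed a few grid cells away from the computed fiber.
This deliberate domain perturbation produces residuals in a thin skin, which are estimated first in the energy norm and then against a regularized Green's function.
\end{abstract}
\maketitle

\section{Introduction}
Let $\T=(\mathbb R/\mathbb Z)^2$ and $\Sc=\mathbb R/2\pi\mathbb Z$. A closed elastic fiber $X(\cdot,t):\Sc\to\mathbb R^2$, immersed in a viscous fluid filling $\T$, moves according to
\begin{equation}\label{pde}
\begin{gathered}
\rho(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla p=\int_\Sc X''(\theta,t)\,\delta(x-X(\theta,t))\,d\theta,\\
\operatorname{div}u=0,\qquad \partial_tX=u(X,t).
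\end{gathered}
\end{equation}
Here a prime denotes $\partial_\theta$, the viscosity and the stiffness are scaled to one, and $\rho\ge0$ is a constant.
The immersed boundary (IB) method \cite{Pes72,Pes02} represents the fluid on a grid of width $h$ and the fiber by markers $X_k^m\approx X(k\Delta\theta,m\tau)$. The two communicate through a regularized delta function $\delta_h$:
\begin{equation}\label{ib}
\begin{gathered}
\begin{aligned}
\rho\Big(\frac{u_h^{m+1}-u_h^m}\tau&+N_h(u_h^m,u_h^{m+1})\Big)-\Delta_hu_h^{m+1}+\nabla_hp_h^{m+1}\\
&=\sum_k\frac{X_{k+1}^{m+\sigma}-2X_k^{m+\sigma}+X_{k-1}^{m+\sigma}}{\Delta\theta^2}\,\delta_h(x-X_k^m)\,\Delta\theta,
\end{aligned}\\
\operatorname{div}_hu_h^{m+1}=0,\qquad
\frac{X_k^{m+1}-X_k^m}\tau=\sum_xu_h^{m+1}(x)\,\delta_h(x-X_k^m)\,h^2 .
\end{gathered}
\end{equation}
The difference operators are those of the staggered grid, and the elastic force is either explicit ($\sigma=0$) or implicit ($\sigma=1$).
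Let $X_h^m$ be the polygon through the markers and let $t_m=m\tau$. For $\Delta\theta$ and $\tau$ at most of order $h$, we prove
\begin{equation}\label{intro}
\max_{t_m\le T}\|X_h^m-X(t_m)\|_{L^\infty(\Sc)}+\Big(\tau\sum_{t_m\le T}\|u_h^m-u(t_m)\|_h^2\Big)^{1/2}\le Ch|\log h|^2,
\end{equation}
where $\|\cdot\|_h$ is the discrete $L^2$-norm.

First-order accuracy of the IB method has long been observed in computations, see e.g.\ \cite{LaPe00}, but the convergence theory concerns simplified problems.
Beyer and LeVeque \cite{BeLe92} analyzed a one-dimensional model.
Mori \cite{Mor08} proved pointwise estimates for the stationary Stokes problem with a prescribed curve and force, and applied them to a small-amplitude dynamic problem.
The stationary theory was developed further by Liu and Mori \cite{LiMo12,LiMo14}, and for finite elements in \cite{HeLe20,SaSu19}.
For the coupled problem, Newren, Fogelson, Guy and Kirby \cite{NFGK07} showed unconditional energy stability of schemes with an implicit force and lagged delta functions.
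The closest convergence result is due to Tong \cite{Ton21}. He regularized the delta function in the coupled Stokes problem and estimated the resulting error, with neither the fluid nor the fiber discretized.
As far as we know, convergence of the discrete method for the coupled nonlinear problem has remained open, even for $\rho=0$.

The obstacle is that $\nabla u$ jumps across the fiber, which is exactly where the velocity is interpolated.
The interpolation error has size $h$ and varies on the scale $h$, so its derivative along the fiber does not tend to zero. This derivative is what the elastic energy measures.
Moreover, when the markers are denser than the grid, as they are in practice, viscosity does not damp all of their modes.

Our use of a regularized Green's function follows the work of Kashiwabara and Kemmochi \cite{KaKe18} on finite elements in a polyhedral approximation of a smooth domain.
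They express the failure of Galerkin orthogonality by residuals in the thin skin between the two boundaries. They then obtain pointwise bounds by testing these residuals against regularized Green's functions, which are estimated dyadically.
A similar skin arises here from a perturbation that we introduce on purpose: the exact force is placed on a smoothed copy of the \emph{computed} fiber, displaced by a distance $\kappa=Kh$.
The resulting flow has no kink near the markers, at the price of a skin residual.
This residual has size $\kappa^{1/2}$ in the energy norm, but only size $\kappa$, up to logarithms, against the solutions of the dual problems.

Two further ideas have precedents.
Fischer and Hensel \cite{FiHe20} adapt a comparison velocity to a mollified perturbed interface, at a scale tied to the error, in their proof of weak--strong uniqueness for two-phase flow.
The principal part $\partial_t+\frac14|\partial_\theta|$ of the fiber equation, whose Green's function we use, underlies the well-posedness theory of Lin and Tong \cite{LiTo19} and of Mori, Rodenberg and Spirn \cite{MRS19}.

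Section \ref{s2} collects notation and tools. Section \ref{s3} states the main theorem and derives the error equations. Energy estimates and $L^2$-estimates follow in Sections \ref{s4} and \ref{s5}, and Section \ref{s6} completes the proof. The appendix treats the displaced potentials.
Generic constants $C,c>0$ may depend on the exact solution, $\rho$, $T$, and on $\varphi$ and $c_1$ below. They never depend on $h$, $\Delta\theta$ or $\tau$. \emph{Except in Sections \ref{s5} and \ref{s6}, they are also independent of $K$.}

\section{Preliminaries}\label{s2}
\subsection{Basic notation}
On $\Sc$ we write $\langle\cdot,\cdot\rangle$ for the $L^2$-product and $\|\cdot\|_p$, $\|\cdot\|_{H^s}$ for the Lebesgue and Sobolev norms.
On $\T$ the $L^2$-product and norm are $(\cdot,\cdot)$ and $\|\cdot\|$. The space $V$ consists of the divergence-free fields in $H^1(\T)^2$ with mean zero.
Distances on $\Sc$ and $\T$ are periodic, and $B(x,r)$ is a disc. We put $\ell=|\log h|$, $F=X''$ and $\dt a^{m+1}=(a^{m+1}-a^m)/\tau$. A superscript $m$ on an exact quantity means evaluation at $t_m$.

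We assume the following.
\begin{itemize}
\item[(A1)] $X\in C^\infty(\Sc\times[0,T])$, and each $X(\cdot,t)$ is an embedding into $\T$, with unit normal $\nu(\theta,t)$. The velocity is continuous, and $u,p$ are smooth in $(x,t)$ up to the fiber from either side. If $\rho=0$, then $u$ has mean zero.
\item[(A2)] $\delta_h(x)=h^{-2}\varphi(x_1/h)\varphi(x_2/h)$, extended periodically, where $\varphi$ is Lipschitz and compactly supported, and $\sum_{j\in\mathbb Z}\varphi(s-j)=1$, $\sum_{j\in\mathbb Z}(s-j)\varphi(s-j)=0$ for all $s$.
\item[(A3)] $1/h$ and $2\pi/\Delta\theta$ are integers, and $\Delta\theta,\tau\le c_1h$ for an arbitrary fixed $c_1$.
\end{itemize}
The hat function and Peskin's four-point function satisfy (A2).

The components of a grid field $v$ live on $\mathcal G_1=h(\mathbb Z^2+(0,\frac12))$ and $\mathcal G_2=h(\mathbb Z^2+(\frac12,0))$ respectively.
Let $D_j$ and $\mu_j$ be the difference quotient and the average formed from the points $x\pm\frac h2e_j$. Let $(\cdot,\cdot)_h$ be the grid sum with weight $h^2$. We set $\operatorname{div}_hv=D_1v_1+D_2v_2$, $\Delta_h=D_1^2+D_2^2$, $N_h(v,w)_i=\sum_jD_j(\mu_iv_j\,\mu_jw_i)$, and
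\[
a_h(v,w)=\sum_{i,j}(D_jv_i,D_jw_i)_h,\qquad c_h(v;w,z)=-\sum_{i,j}(\mu_iv_j\,\mu_jw_i,D_jz_i)_h .
\]
Since $\mu_jw_i\,D_jw_i=\frac12D_j(w_i^2)$, we have $c_h(v;w,w)=0$ whenever $\operatorname{div}_hv=0$.
Let $V_h$ be the space of grid fields with $\operatorname{div}_hv=0$ and mean zero, and let $\gh v^2=a_h(v,v)$. Discrete Fourier series give
\begin{equation}\label{sob}
\|v\|_h\le C\gh v,\qquad \max|v|\le C\ell^{1/2}\gh v\qquad(v\in V_h).
\end{equation}

Define $(I_hv)_i(x)=h^2\sum_{y\in\mathcal G_i}v_i(y)\delta_h(y-x)$. By (A2), $I_h$ reproduces affine functions locally, and $|\nabla I_hv(x)|$ is bounded by $C$ times the largest $|D_jv_i|$ within distance $Ch$ of $x$.
Let $J^mv$ be the piecewise linear function on $\Sc$ with the value $I_hv(X_k^m)$ at $\theta_k=k\Delta\theta$.

We start from $X_k^0=X(\theta_k,0)$ and $u_h^0=\Pi u^0$, with $\Pi$ defined in Section \ref{s23}.
For $\rho>0$, both \eqref{pde} and \eqref{ib} conserve the mean velocity. For $\rho=0$ we require $u_h^{m+1}$ to have mean zero. Thus \eqref{ib} says that $u_h^{m+1}\in u_h^0+V_h$, that $\dt X_h^{m+1}=J^mu_h^{m+1}$, and that
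\begin{equation}\label{weak}
\rho(\dt u_h^{m+1},v)_h+\rho c_h(u_h^m;u_h^{m+1},v)+a_h(u_h^{m+1},v)=-\langle(X_h^{m+\sigma})',(J^mv)'\rangle
\end{equation}
for all $v\in V_h$. Each step is a coercive linear problem, so it has a unique solution.

\subsection{Skin estimates}
Fix a small $\varepsilon_0\in(0,\frac18]$ depending only on $X$. A curve $\gamma$ is \emph{admissible} at time $t$ if $\|\gamma-X(\cdot,t)\|_{W^{1,\infty}}\le3\varepsilon_0$.
Admissible curves form a convex set. Extending $\gamma-X$ to $\T$ with a small Lipschitz constant shows that each of them is the image of $X(\cdot,t)$ under a uniformly bi-Lipschitz map of $\T$.

\begin{lem}
Let $\gamma,\tilde\gamma$ be admissible, $g\in L^2(\T)$, $v\in H^1(\T)$ and $r>0$. Then
\begin{align}
\|v\circ\gamma\|_{H^{1/2}}&\le C\|v\|_{H^1(\T)},\label{trace}\\
\int_\Sc\|g\|_{L^2(B(\gamma(\theta),r))}^2\,d\theta&\le Cr\|g\|^2,\label{balls}\\
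\|v\circ\gamma-v\circ\tilde\gamma\|_2&\le C\|\gamma-\tilde\gamma\|_\infty^{1/2}\|\nabla v\|.\label{skin}
\end{align}
\end{lem}
\begin{proof}
The first bound is the trace theorem after a bi-Lipschitz change of variables. The second follows from Fubini's theorem, because $\gamma^{-1}(B(x,r))$ has measure at most $Cr$.
For the third, let $r=\|\gamma-\tilde\gamma\|_\infty$ and let $v_r(x)$ be the mean of $v$ over $B(x,r)$. For $|x-\tilde x|\le r$, Poincar\'e's inequality gives
\[
|v_r(x)-v_{r/2}(x)|+|v_r(x)-v_r(\tilde x)|\le C\|\nabla v\|_{L^2(B(x,2r))}.
\]
Apply \eqref{balls}, and sum over the radii $2^{-j}r$ on each of the two curves.
\end{proof}

\subsection{Restriction and extension operators}\label{s23}
We use the standard compatible splines on the staggered grid.
Let $B_k$ be the $k$-fold convolution of the indicator function of $[-\frac12,\frac12]$, and let $B^{kl}(x)=h^{-2}B_k(x_1/h)B_l(x_2/h)$. For a field $z$ on $\T$ and a grid field $v$, put
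\begin{gather*}
(\Pi z)_1=(z_1*B^{12})|_{\mathcal G_1},\qquad(\Pi z)_2=(z_2*B^{21})|_{\mathcal G_2},\\
\bar v_1=h^2\sum_{y\in\mathcal G_1}v_1(y)B^{32}(\cdot-y),\qquad\bar v_2=h^2\sum_{y\in\mathcal G_2}v_2(y)B^{23}(\cdot-y).
\end{gather*}
Define $v^*$ by $(\Pi z,v)_h=(z,v^*)$. It has the same form as $\bar v$, with $B^{12},B^{21}$ in place of $B^{32},B^{23}$.
The identity $\partial_1B^{k+1,l}=D_1B^{kl}$ and its analogue in $x_2$ show that $\Pi V\subset V_h$, and that $\bar v\in V$ for $v\in V_h$.
The operator $\Pi$ preserves means and locally reproduces affine functions. Moreover,
\begin{equation}\label{stab}
\begin{gathered}
\|\Pi z\|_h\le\|z\|,\qquad\gh{\Pi z}\le\|\nabla z\|,\qquad\|\bar v\|\le\|v\|_h,\qquad\|\nabla\bar v\|\le\gh v,\\
c\|v\|_h\le\|v^*\|\le\|v\|_h,\qquad\|v^*-\bar v\|\le Ch\gh v .
\end{gathered}
\end{equation}

\begin{lem}
Let $\omega(z)=\sup_{|a|\le5h}\|\nabla z(\cdot+a)-\nabla z\|$. For $z,q\in H^1(\T)^2$ and $v\in V_h$,
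\begin{align}
|a_h(\Pi z,v)-(\nabla z,\nabla\bar v)|&\le C\omega(z)\gh v,\label{q1}\\
|a_h(\Pi z,\Pi q)-(\nabla z,\nabla q)|&\le C\omega(z)\omega(q).\label{q2}
\end{align}
\end{lem}
\begin{proof}
Fix $i,j$, and let $g=\partial_jz_i$ and $\tilde g=\partial_jq_i$. There are weights $B,\hat B$ among the $B^{kl}$ such that $D_j(\Pi z)_i=g*B$ and $(g,\partial_j\bar v_i)=(g*\hat B,D_jv_i)_h$.
Both weights have integral one, so $\|g*B-g*\hat B\|_h\le C\omega(z)$. This proves \eqref{q1}.
Since $h^2\sum_yB(\cdot-y)=1$, the difference $(g,\tilde g)-(g*B,\tilde g*B)_h$ equals
\[
\frac{h^2}2\sum_y\iint B(x-y)B(\tilde x-y)\big(g(x)-g(\tilde x)\big)\big(\tilde g(x)-\tilde g(\tilde x)\big)\,dx\,d\tilde x .
\]
The Cauchy--Schwarz inequality gives \eqref{q2}.
\end{proof}

\subsection{Layer potentials}
Let $G$ be the periodic Stokeslet with mean zero. It is smooth away from the origin, and near the origin it differs from $\frac1{4\pi}(-\log|x|\,I+x\otimes x/|x|^2)$ by a smooth function. The map $g\mapsto G*g$ is bounded from $H^j(\T)^2$ to $H^{j+2}(\T)^2\cap V$.
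For admissible $\gamma$ and $f\in L^2(\Sc)^2$, the potential $S[f,\gamma]=\int_\Sc G(\cdot-\gamma(\theta))f(\theta)\,d\theta$ belongs to $V$ and satisfies
\begin{equation}\label{dual}
(\nabla S[f,\gamma],\nabla v)=\langle f,v\circ\gamma\rangle\quad(v\in V),\qquad(S[f,\gamma],g)=\langle f,(G*g)\circ\gamma\rangle .
\end{equation}

\begin{lem}\label{pot}
Let $z=S[f,\gamma]$. If $\gamma$ is admissible and $|x-\tilde x|\le r\le\frac12$, then
\begin{gather}
\|\nabla z\|+h^{-1/2}\omega(z)\le C\|f\|_2,\label{mod}\\
|z(x)|\le C\|f\|_\infty,\qquad|z(x)-z(\tilde x)|\le Cr|\log r|\,\|f\|_\infty.\label{loglip}
\end{gather}
If $\gamma=X+s\nu$ with $|s|$ small, then, uniformly in $s$ and $t$,
\begin{equation}\label{nt}
\|\mathcal N(\nabla z)\|_2\le C\|f\|_2,\qquad\|\mathcal N(\nabla^2z)\|_2\le C\|f\|_{H^1},
\end{equation}
where $\mathcal Ng(\theta)=\sup\{|g(x)|:0<|x-\gamma(\theta)|\le3\operatorname{dist}(x,\gamma(\Sc))\}$.
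\end{lem}
\begin{proof}
Since $z(\cdot+a)=S[f,\gamma-a]$, the bound \eqref{mod} follows from \eqref{dual}, \eqref{trace} and \eqref{skin}. For \eqref{loglip}, use $|G(x)|\le C(1+|\log|x||)$ on the part of the curve within distance $2r$, and $|\nabla G(x)|\le C/|x|$ on the rest.

For \eqref{nt} we use the following classical theorem, which holds even on Lipschitz curves \cite{CMM82,FKV88}. If $k$ is smooth off the origin, odd, and homogeneous of degree $-1$, then the nontangential maximal function of $\int k(\cdot-\gamma)f\,d\theta$ has $L^2$-norm at most $C\|f\|_2$.
This applies to the singular part of $\nabla G$.
In complex notation, with $\zeta=x-\gamma(\theta)$, the singular part of $\nabla^2G$ is a combination of $\zeta^{-2}$, $\bar\zeta\zeta^{-3}$ and their conjugates. We have
\[
\gamma'\zeta^{-2}=\partial_\theta(\zeta^{-1}),\qquad2\gamma'\bar\zeta\zeta^{-3}=\partial_\theta(\bar\zeta\zeta^{-2})+\bar\gamma'\zeta^{-2}.
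\]
One integration by parts therefore reduces the second bound to the same theorem.
\end{proof}

For $\gamma=X+s\nu$ we also have
\begin{equation}\label{split}
G(\gamma(\theta)-\gamma(\alpha))=-\tfrac1{4\pi}\log\big|2\sin\tfrac{\theta-\alpha}2\big|\,I+k(\theta,\alpha,s,t)
\end{equation}
with $k$ smooth in all its variables. Put $Mf=S[f,X]\circ X$, and let $\Lambda$ be the Fourier multiplier $|j|$ on $\Sc$. The logarithmic kernel in \eqref{split} has the multiplier $1/(4|j|)$ for $j\neq0$. Hence
\begin{equation}\label{symbol}
\|Mf\|_{H^1}+\|(Mf)''+\tfrac14\Lambda f\|_2\le C\|f\|_2 .
\end{equation}

Finally, let $g_0=-\rho(\partial_tu+u\cdot\nabla u)$. Both of its one-sided limits on the fiber equal $-\rho\,\partial_t^2X$, so $g_0$ is Lipschitz in $(x,t)$, as is $u$. It follows that
\begin{equation}\label{ureg}
u=u_{\rm r}+S[F,X],\qquad u_{\rm r}=G*g_0+\textstyle\int_\T u\,dx,
\end{equation}
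with $u_{\rm r}(t)$ bounded in $C^2(\T)$. It also follows that $\rho\,\partial_tu=-g_0-\rho\operatorname{div}(u\otimes u)$ is Lipschitz in time with values in $H^{-1}(\T)$.

\section{Main theorem and the error equations}\label{s3}
Let $Y^m=X_h^m-X^m\in H^1(\Sc)^2$ and $e^m=u_h^m-\Pi u^m\in V_h$.

\begin{thm}\label{main}
Assume {\rm(A1)--(A3)} and let $\rho\ge0$. There exist $h_0,c_0,C>0$ with the following property. If $h\le h_0$, and if either $\sigma=1$, or $\sigma=0$ and $\tau\le c_0h$, then
\begin{align}
\max_{t_m\le T}\big(\|Y^m\|_{H^1}+\rho^{1/2}\|e^m\|_h\big)&\le Ch^{1/2},\label{mainE}\\
\max_{t_m\le T}\|Y^m\|_2+\Big(\tau\sum_{t_m\le T}\|e^m\|_h^2\Big)^{1/2}&\le Ch|\log h|^{3/2},\label{main2}\\
\max_{t_m\le T}\|Y^m\|_\infty&\le Ch|\log h|^2.\label{mainI}
\end{align}
\end{thm}

\begin{rem}
(i) Since $u$ is Lipschitz, $\Pi u^m$ differs from the grid values of $u^m$ by $O(h)$. Thus \eqref{intro} follows.

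(ii) Neither the deformation nor $T$ is assumed small. No lower bound on $\Delta\theta/h$ is needed, even for the explicit scheme.

(iii) We do not claim that the powers of $|\log h|$ are optimal. Nonlinear tension laws and membranes in three dimensions are not covered.
\end{rem}

We first construct the comparison flow at a fixed time level, whose index we omit. Let $\kappa=Kh$ with $K\ge K_0$, where $K_0$ is a large constant. We always take $h$ small in terms of $K$; in particular $K^5h\ell^2\le1$. Suppose that
\begin{equation}\label{H}
\|Y\|_{H^1}\le\varepsilon_0\kappa^{1/2}.
\end{equation}
The average $Y_\kappa(\theta)=\kappa^{-1}\int_\theta^{\theta+\kappa}Y$ then satisfies
\begin{equation}\label{moll}
\|Y_\kappa'\|_\infty\le\varepsilon_0,\qquad\|Y-Y_\kappa\|_\infty\le\varepsilon_0\kappa,\qquad\|Y-Y_\kappa\|_2\le\kappa^{3/2}.
\end{equation}
Define the \emph{smoothed fiber} and the \emph{displaced fiber} by
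\[
\hat X=X+Y_\kappa,\qquad Z=\hat X+\kappa\nu .
\]
Both are admissible, although the polygon $X_h$ need not be.
For $\theta\in[\theta_k,\theta_{k+1}]$, the markers $X_k,X_{k+1}$ lie within $C\Delta\theta+2\varepsilon_0\kappa$ of $\hat X(\theta)$. We choose $K_0$ so large that the values of $I_h\Pi z$ on the segment $[X_k,X_{k+1}]$ depend only on the restriction of $z$ to
\[
B_\theta=B(\hat X(\theta),\kappa/2).
\]

The first lemma gives the cost of moving a force from the markers to $Z$.

\begin{lem}\label{force}
Assume \eqref{H}. For $f\in L^\infty(\Sc)^2$, $z=S[f,Z]$ and $v\in V_h$,
\begin{gather}
|a_h(\Pi z,v)-\langle f,Jv\rangle|\le C\big(\kappa^{1/2}\|f\|_2+K^3h\ell^{1/2}\|f\|_\infty\big)\gh v,\label{P1}\\
\|Jv\|_2\le C\gh v,\qquad\|(Jv)'\|_2\le C(K/h)^{1/2}\gh v.\label{Jv}
\end{gather}
\end{lem}
\begin{proof}
By \eqref{q1}, \eqref{mod}, \eqref{dual} and \eqref{skin},
\[
|a_h(\Pi z,v)-\langle f,\bar v\circ\hat X\rangle|\le C\kappa^{1/2}\|f\|_2\gh v .
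\]
Let $\mathcal B$ be the set of $\theta$ where $|Y-Y_\kappa|>h$ or $|Y'|>1$. By \eqref{H} and \eqref{moll}, $|\mathcal B|\le2K^3h$. On $\mathcal B$ we use the bound $|Jv-\bar v\circ\hat X|\le C\ell^{1/2}\gh v$ from \eqref{sob}.
If $\theta\notin\mathcal B$, the two adjacent markers lie within $Ch$ of $\hat X(\theta)$. Regarding $\nabla_hv$ as piecewise constant, we then have
\[
|Jv(\theta)-\bar v(\hat X(\theta))|\le C\|\nabla_hv\|_{L^2(B(\hat X(\theta),Ch))}.
\]
By \eqref{balls}, the $L^2(\Sc)$-norm of the right side is at most $Ch^{1/2}\gh v$. This proves \eqref{P1} and, with \eqref{trace}, the first part of \eqref{Jv}. The second part follows from \eqref{balls}, \eqref{H} and
\[
|(Jv)'(\theta)|\le Ch^{-1}\|\nabla_hv\|_{L^2(B(\hat X(\theta),\kappa))}\,(1+|Y'(\theta)|).\qedhere
\]
\end{proof}

The second lemma gives the benefit: the interpolated flow is now accurate together with its derivative along the fiber. It is proved in Appendix \ref{app}.

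\begin{lem}\label{vel}
Assume \eqref{H}. For $f\in H^1(\Sc)^2$, let $z=S[f,Z]$ and $|f|_*=\min\{\ell\|f\|_\infty,\|f\|_{H^1}\}$. Then
\begin{align}
\|J\Pi z-Mf\|_2&\le C(\|Y\|_2+\kappa\ell)|f|_*,\label{P2a}\\
\|(J\Pi z-Mf)'\|_2&\le C\big(\kappa^{1/2}|f|_*+\kappa\|f\|_{H^1}\big).\label{P2b}
\end{align}
For $g\in C^2(\T)^2$, the function $J\Pi g-g\circ X$ obeys the same bounds, with $\|g\|_{C^2}$ in place of both norms of $f$.
\end{lem}

Whenever $Y^m$ satisfies \eqref{H}, we define
\[
z^m=S[F^m,Z^m],\quad U^m=u_{\rm r}^m+z^m,\quad w^{m+1}=u_h^{m+1}-\Pi U^m,\quad\beta^{m+1}=U^m-u^{m+1}.
\]
Then $w^{m+1}\in V_h$, and $|U^m|\le C$ by \eqref{loglip}. We also introduce the residuals
\begin{align*}
\Res_1(v)&=\langle F^{m+\sigma},J^mv\rangle-a_h(\Pi z^m,v),\\
\Res_2(v)&=-a_h(\Pi u_{\rm r}^m,v)-\rho(\Pi\dt u^{m+1},v)_h-\rho c_h(\Pi u^m;\Pi u^m,v),\\
\Res_3(v)&=\rho c_h(\Pi u^m;\Pi u^m,v)-\rho c_h(u_h^m;u_h^{m+1},v).
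\end{align*}
The first of these is the skin residual.

\begin{lem}
If $Y^m$ satisfies \eqref{H}, then for all $v\in V_h$
\begin{equation}\label{err}
\rho(\dt e^{m+1},v)_h+a_h(w^{m+1},v)+\langle(Y^{m+\sigma})',(J^mv)'\rangle=\sum_{i=1}^3\Res_i(v),
\end{equation}
and $|\Res_2(v)|\le Ch\gh v$. Furthermore,
\begin{gather}
\dt Y^{m+1}=J^mw^{m+1}+r^m,\quad\|r^m\|_2\le C(\|Y^m\|_2+\kappa\ell),\quad\|r^m\|_{H^1}\le C\kappa^{1/2},\label{errY}\\
e^{m+1}=w^{m+1}+\Pi\beta^{m+1},\qquad\|\beta^{m+1}\|+\|U^m-u^m\|\le C(\|Y^m\|_2+\kappa).\label{beta}
\end{gather}
\end{lem}
\begin{proof}
Equation \eqref{err} is \eqref{weak} with $X_h=X+Y$ inserted.
Up to errors bounded by $Ch\gh v$, the three terms of $-\Res_2(v)$ equal $(g_0,\bar v)$, $\rho(\partial_tu,\bar v)$ and $-\rho(u\otimes u,\nabla\bar v)$ at time $t_m$. This follows from \eqref{q1}, \eqref{stab} and the regularity recorded with \eqref{ureg}. These three expressions sum to zero.

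Next, $r^m=J^m\Pi U^m-\dt X^{m+1}$ and $\partial_tX=u_{\rm r}\circ X+MF$, so \eqref{errY} follows from Lemma \ref{vel}.

For $g\in L^2(\T)^2$ and $q=G*g$, \eqref{dual} gives
\begin{equation}\label{Uu}
(U^m-u^m,g)=\langle F^m,q\circ Z^m-q\circ X^m\rangle .
\end{equation}
Integrate $\nabla q$ along the segments from $X^m$ to $Z^m$, and use \eqref{trace} on the intermediate curves. The right side is then at most $C\|Z^m-X^m\|_2\|g\|$, which yields \eqref{beta}.
\end{proof}

\section{Energy estimates}\label{s4}
Let $E^m=\rho\|e^m\|_h^2+\|Y^m\|_{H^1}^2$.

\begin{prop}\label{energy}
There exist $C_*\ge1$ and $c_*>0$, independent of $K$, such that the following holds. Suppose that $Y^m$ satisfies \eqref{H} for $m_0\le m<n$, where $t_n\le T$. If $\sigma=0$, suppose also that $K\tau\le c_*h$. Then
\begin{equation}\label{en}
E^n+\tau\sum_{m=m_0}^{n-1}\gh{w^{m+1}}^2\le C_*\big(E^{m_0}+\kappa^2+(t_n-t_{m_0})\kappa\big).
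\end{equation}
\end{prop}

For the proof, set $\beta^{m_0}=\beta^{m_0+1}$ and $w^{m_0}=e^{m_0}-\Pi\beta^{m_0}$. Take $v=w:=w^{m+1}$ in \eqref{err}. By \eqref{errY} and \eqref{beta},
\begin{equation}\label{test}
\begin{aligned}
&\rho(\dt w^{m+1},w)_h+\gh w^2+\langle(Y^{m+\sigma})',(\dt Y^{m+1})'\rangle\\
&\qquad=\sum_{i=1}^3\Res_i(w)+\langle(Y^{m+\sigma})',(r^m)'\rangle-\rho(\dt\beta^{m+1},w^*)=:I_1+I_2+I_3 .
\end{aligned}
\end{equation}
From \eqref{errY} we have $|I_2|\le C\kappa^{1/2}\|Y^{m+\sigma}\|_{H^1}$.

\begin{lem}
$|I_1|\le C(\kappa^{1/2}+\rho\|w^m\|_h)\gh w$.
\end{lem}
\begin{proof}
Since $K^3h\ell^{1/2}\le\kappa^{1/2}$, Lemma \ref{force} gives $|\Res_1(w)|\le C\kappa^{1/2}\gh w$. The term $\Res_2$ has already been estimated. Skew-symmetry allows us to replace $u_h^{m+1}$ by $\Pi U^m$ in $\Res_3(w)$, so
\[
\Res_3(w)=-\rho c_h(e^m;\Pi U^m,w)-\rho c_h(\Pi u^m;\Pi(U^m-u^m),w).
\]
It remains to use \eqref{beta} and the boundedness of $U^m$ and $u^m$.
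\end{proof}

\begin{lem}
If $m=m_0$, then $I_3=0$. Otherwise
\[
|I_3|\le C\kappa^{1/2}\gh w+C\rho\gh{w^m}\|w\|_h .
\]
\end{lem}
\begin{proof}
Let $m>m_0$ and $\xi^m=U^m-u^m$. Then $\dt\beta^{m+1}=\dt\xi^m-(\dt u^{m+1}-\dt u^m)$.
After multiplication by $\rho$, the bracket is bounded in $L^2(\T)$ and is $O(\tau)$ in $H^{-1}(\T)$. Writing $w^*=\bar w+(w^*-\bar w)$, we see that it contributes at most $Ch\gh w$.

Let $Z_s$ and $X_s$, $0\le s\le1$, interpolate linearly between the levels $m-1$ and $m$. By \eqref{Uu}, with $q=G*g$,
\begin{align*}
(\dt\xi^m,g)&=\langle\dt F^m,q\circ Z^m-q\circ X^m\rangle\\
&\quad+\int_0^1\big\langle F^{m-1},\nabla q(Z_s)\,\dt Z^m-\nabla q(X_s)\,\dt X^m\big\rangle\,ds .
\end{align*}
All convex combinations of these curves are admissible at time $t_m$. Moreover $\|Z_s-X_s\|_\infty\le C\kappa^{1/2}$ and $\|\dt Z^m-\dt X^m\|_2\le C\kappa+\|\dt Y^m\|_2$. Applying \eqref{trace} to $\nabla q$ and $\nabla^2q$, we obtain
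\[
|(\dt\xi^m,g)|\le C\min\{\kappa^{1/2}\|g\|_{H^1(\T)},\|g\|\}+C\|\dt Y^m\|_2\|g\| .
\]
Use this with $g=\bar w$ and with $g=w^*-\bar w$. Finally, $\|\dt Y^m\|_2\le C(\gh{w^m}+\kappa^{1/2})$ by \eqref{errY} and \eqref{Jv}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
The last term on the left of \eqref{test} equals
\[
\tfrac12\dt\|(Y^{m+1})'\|_2^2+(\sigma-\tfrac12)\tau\|(\dt Y^{m+1})'\|_2^2 .
\]
By \eqref{errY} and \eqref{Jv},
\begin{equation}\label{cfl}
\tau\|(\dt Y^{m+1})'\|_2^2\le C(K\tau/h)\gh w^2+C\tau\kappa .
\end{equation}
When $\sigma=0$, the first term on the right is absorbed if $c_*$ is small. The same two estimates give $\dt\|Y^{m+1}\|_2^2\le C\|Y^{m+1}\|_2(\gh w+\kappa^{1/2})$.
Let $\tilde E^m=\rho\|w^m\|_h^2+\|Y^m\|_{H^1}^2$. Young's inequality now yields
\[
\dt\tilde E^{m+1}+\gh{w^{m+1}}^2\le\tfrac12\gh{w^m}^2+C(\tilde E^m+\tilde E^{m+1}+\kappa),
\]
where the first term on the right is absent for $m=m_0$. The discrete Gronwall inequality gives \eqref{en} with $\tilde E$ in place of $E$, at every level up to $n$. We pass from $\tilde E$ to $E$ by \eqref{beta}.
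\end{proof}

The bound \eqref{en} has the same order $\kappa$ as the hypothesis \eqref{H}, so one value of $K$ suffices only for a short time. That time is independent of $K$, which allows us to restart with a wider skin.

\begin{proof}[Proof of \eqref{mainE}]
Let $T_0=\varepsilon_0^2/(3C_*)$, and suppose that $E^{m_0}\le T_0\kappa$ and $\kappa\le T_0$. Induction on $n$ in \eqref{en} shows that $E^n\le\varepsilon_0^2\kappa$ as long as $t_n-t_{m_0}\le T_0$.
Since $\varepsilon_0^2\kappa=T_0\cdot3C_*\kappa$, the argument can be restarted from the last such level with $K$ replaced by $3C_*K$.

We begin with $K=K_0$, which is allowed because $E^0\le Ch^2$. If $\tau\le T_0/2$, at most $2T/T_0+1$ stages cover $[0,T]$. The finitely many values of $K$ that occur do not depend on $h$, $\Delta\theta$ or $\tau$. Let $K_1$ be the largest, put $c_0=c_*/K_1$, and choose $h_0$ small in terms of $K_1$. Then $E^m\le\varepsilon_0^2K_1h$ for all $t_m\le T$.
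\end{proof}

\section{$L^2$-estimates}\label{s5}
From now on $K=K_1$, so that $\kappa\le Ch$ and \eqref{H} holds at every level. Proposition \ref{energy} with $m_0=0$ shows that
\begin{equation}\label{eta}
\eta_m:=h\ell+(h\ell)^{1/2}\gh{w^{m+1}}\qquad\text{satisfies}\qquad\tau\sum_m\eta_m^2\le Ch^2\ell^2 .
\end{equation}
By \eqref{sob}, $\max|u_h^{m+1}|\le C(1+\ell^{1/2}\gh{w^{m+1}})$. Together with \eqref{mainE}, this gives
\begin{equation}\label{prod}
\rho\|e^j\|_h\max|u_h^{m+1}|\le C(\rho\|e^j\|_h+\eta_m)\qquad(j=m,m+1).
\end{equation}
Since $\Res_3(v)=-\rho c_h(e^m;u_h^{m+1},v)-\rho c_h(\Pi u^m;u_h^{m+1}-\Pi u^m,v)$, it follows that
\begin{equation}\label{res23}
|\Res_2(v)|+|\Res_3(v)|\le C\big(\eta_m+\rho\|e^m\|_h+\rho\|e^{m+1}\|_h\big)\gh v .
\end{equation}

Let $q^m=G*(e^m)^*$. Then $\|q^m\|_{H^2(\T)}\le C\|e^m\|_h$, and
\begin{equation}\label{qdef}
(e^m,\Pi\phi)_h=((e^m)^*,\phi)=(\nabla q^m,\nabla\phi)\qquad(\phi\in V).
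\end{equation}
Let $P$ be the Fourier projection on $\Sc$ onto the frequencies $|j|\le1/h$. For $\psi$ in its range,
\begin{equation}\label{bern}
\|\psi\|_\infty\le Ch^{-1/2}\|\psi\|_2,\qquad\ell^{-1/2}\|\psi\|_\infty+h^{1/2}\|\psi\|_{H^1}\le C\|\psi\|_{H^{1/2}} .
\end{equation}
By \eqref{mainE}, the discarded frequencies of the error satisfy
\begin{equation}\label{tail}
\|Y^m-PY^m\|_\infty+\|Y^m-PY^m\|_{H^{1/2}}\le Ch^{1/2}\|Y^m\|_{H^1}\le Ch .
\end{equation}
To account for inertia, we work with the corrected error
\[
y^m=P(Y^m+\rho\,q^m\circ Z^m).
\]
From \eqref{tail} and \eqref{trace},
\begin{equation}\label{Yy}
\|Y^m\|_{H^s}\le\|y^m\|_{H^s}+C\rho\|\nabla q^m\|+Ch\qquad(s=0,\tfrac12).
\end{equation}

\begin{prop}\label{L2}
We have
\[
\max_m\big(\|y^m\|_2^2+\rho\|\nabla q^m\|^2\big)+\tau\sum_m\|e^m\|_h^2\le Ch^2\ell^3 .
\]
\end{prop}

The proof tests \eqref{err} with two dual flows, one driven in the bulk and one driven on the displaced fiber.

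\begin{lem}\label{bulk}
For $t_n\le T$,
\[
\rho\|\nabla q^n\|^2+\tau\sum_{m\le n}\|e^m\|_h^2\le Ch^2\ell^2+C\tau\sum_{m\le n}\big(\|y^m\|_{H^{1/2}}^2+\rho\|\nabla q^m\|^2\big).
\]
\end{lem}
\begin{proof}
Write $q,e,w$ for the quantities at level $m+1$, and take $v=\Pi q$ in \eqref{err}. By \eqref{qdef}, the first term is at least $\frac\rho2\dt\|\nabla q^{m+1}\|^2$. Since $(\nabla q,\nabla\bar w)=(e^*,\bar w)$, the bounds \eqref{q1}, \eqref{stab} and \eqref{beta} give
\[
a_h(w,\Pi q)\ge c\|e\|_h^2-C(\eta_m+\|Y^m\|_2)\|e\|_h .
\]

For the terms on the fiber, let $A(\theta)$ be the mean of $\nabla q$ over $B(\hat X^m(\theta),2\kappa)$. Let $b(\theta)$ be the $L^2$-norm of $\nabla^2q$ over the same disc. Then
\[
\|A\|_{H^{1/2}}+\ell^{-1}\|A\|_\infty+h^{-1/2}\|b\|_2+\|b\|_\infty\le C\|e\|_h .
\]
The first bound is \eqref{trace} for a mollification of $\nabla q$. The second follows by comparing means over dyadic discs, the third is \eqref{balls}, and the fourth is immediate.
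On the disc, $q$ differs from an affine function with gradient $A(\theta)$ by at most $Chb(\theta)$. Since $I_h\Pi$ reproduces affine functions and $X_h'=X'+Y'$,
\begin{align*}
|J^m\Pi q-q\circ Z^m|&\le Ch(|A|+b),\\
|(J^m\Pi q)'-A(X^m)'|&\le Cb+C(|A|+b)|(Y^m)'| .
\end{align*}
The first inequality, with \eqref{q2}, \eqref{mod} and \eqref{dual}, gives $|\Res_1(\Pi q)|\le Ch\|e\|_h$. The second, with \eqref{mainE} and the duality of $H^{-1/2}$ and $H^{1/2}$, gives
\[
|\langle(Y^{m+\sigma})',(J^m\Pi q)'\rangle|\le C(\|Y^{m+\sigma}\|_{H^{1/2}}+h\ell)\|e\|_h .
\]
We add \eqref{res23} and apply Young's inequality to obtain
\begin{align*}
\rho\,\dt\|\nabla q^{m+1}\|^2+c\|e^{m+1}\|_h^2&\le\tfrac c2\|e^m\|_h^2+C\eta_m^2+C\rho\|\nabla q^{m+1}\|^2\\
&\quad+C\|Y^m\|_{H^{1/2}}^2+C\|Y^{m+1}\|_{H^{1/2}}^2 .
\end{align*}
Now sum over $m$, using $e^0=0$, \eqref{eta} and \eqref{Yy}.
\end{proof}

\begin{lem}\label{fiber}
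Let $R^m=\dt y^{m+1}+\frac14\Lambda y^{m+1}$. For $\psi$ in the range of $P$,
\begin{equation}\label{R}
|\langle R^m,\psi\rangle|\le C\big(h\ell\|\psi\|_\infty+h^{3/2}\|\psi\|_{H^1}+s_m\|\psi\|_2\big),
\end{equation}
where $s_m=\eta_m+\|e^m\|_h+\|e^{m+1}\|_h+\|Y^m\|_2+\|Y^{m+1}\|_2$.
\end{lem}
\begin{proof}
Let $z=S[\psi,Z^m]$, $v=\Pi z$ and $w=w^{m+1}$, and take $M$ at time $t_m$. By \eqref{qdef} and \eqref{dual}, $(\dt e^{m+1},v)_h=\langle\psi,(\dt q^{m+1})\circ Z^m\rangle$. Hence \eqref{err} and \eqref{errY} give
\begin{equation}\label{rep}
\langle\psi,\dt Y^{m+1}+\rho(\dt q^{m+1})\circ Z^m\rangle+\langle(Y^{m+\sigma})',(M\psi)'\rangle=I_1+I_2+I_3+I_4,
\end{equation}
where
\begin{align*}
I_1&=\langle\psi,J^mw\rangle-a_h(v,w),&I_2&=\langle(Y^{m+\sigma})',(M\psi-J^mv)'\rangle,\\
I_3&=\langle\psi,r^m\rangle+\Res_2(v)+\Res_3(v),&I_4&=\Res_1(v).
\end{align*}
By \eqref{P1} and \eqref{bern}, $|I_1|\le C\eta_m\|\psi\|_2$.
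By \eqref{P2b} and \eqref{mainE}, $|I_2|\le Ch\ell\|\psi\|_\infty+Ch^{3/2}\|\psi\|_{H^1}$.
By \eqref{errY}, \eqref{res23} and \eqref{mod}, $|I_3|\le Cs_m\|\psi\|_2$.

For $I_4$, the bound \eqref{P1} would give only $h^{1/2}$. We gain another half order because $v$ is itself the restriction of a potential. Indeed, \eqref{q2}, \eqref{mod} and \eqref{dual} yield
\[
|a_h(\Pi z^m,\Pi z)-\langle F^m,z\circ Z^m\rangle|\le Ch\|\psi\|_2,
\]
and \eqref{loglip} yields $\|J^m\Pi z-z\circ Z^m\|_\infty\le Ch\ell\|\psi\|_\infty$. Since $|F^{m+\sigma}-F^m|\le Ch$, we conclude that $|I_4|\le Ch\ell\|\psi\|_\infty$.

It remains to show that the left side of \eqref{rep} differs from $\langle R^m,\psi\rangle$ by at most $Cs_m\|\psi\|_2$.
By \eqref{cfl}, $\|(Y^{m+1}-Y^m)'\|_2\le C\eta_m$. Thus \eqref{symbol} allows us to replace $\langle(Y^{m+\sigma})',(M\psi)'\rangle$ by $\frac14\langle\Lambda Y^{m+1},\psi\rangle$.
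Next, $\|\Lambda(q^{m+1}\circ Z^{m+1})\|_2\le C\|e^{m+1}\|_h$ by \eqref{trace} applied to $\nabla q^{m+1}$. Finally, $\|\dt Z^{m+1}\|_\infty\le C(1+\max|u_h^{m+1}|)$, so \eqref{trace} and \eqref{prod} give
\[
\frac\rho\tau\|q^{m+1}\circ Z^{m+1}-q^{m+1}\circ Z^m\|_2\le C\rho\|e^{m+1}\|_h\|\dt Z^{m+1}\|_\infty\le Cs_m.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{L2}]
Take $\psi=y^{m+1}$ in \eqref{R}. By \eqref{bern}, the first two terms on the right are at most $Ch\ell^{3/2}\|y^{m+1}\|_{H^{1/2}}$. We sum over $m$ and use \eqref{eta}, \eqref{Yy} and $\|y^0\|_{H^1}\le Ch$. For every $\epsilon>0$ this gives
\begin{align*}
\|y^n\|_2^2+\tau\sum_{m\le n}\|y^m\|_{H^{1/2}}^2&\le\epsilon\tau\sum_{m\le n}\|e^m\|_h^2+C_\epsilon h^2\ell^3\\
&\quad+C_\epsilon\tau\sum_{m\le n}\big(\|y^m\|_2^2+\rho\|\nabla q^m\|^2\big).
\end{align*}
Add a large multiple of this inequality to that of Lemma \ref{bulk}, so that the $H^{1/2}$-terms are absorbed. Then choose $\epsilon$ small enough to absorb the terms $\|e^m\|_h^2$. The discrete Gronwall inequality completes the proof.
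\end{proof}

Proposition \ref{L2} and \eqref{Yy} prove \eqref{main2}. They also show that $\tau\sum_ms_m^2\le Ch^2\ell^3$.

\section{End of the proof of the main theorem}\label{s6}
Fix $t_n\le T$, a point $\theta_0\in\Sc$ and a unit vector $a\in\mathbb R^2$. The regularized Green's function of $\dt+\frac14\Lambda$ is
\[
\psi^m(\theta)=\frac a{2\pi}\sum_{|j|\le1/h}\Big(1+\frac{\tau|j|}4\Big)^{-(n-m)}e^{ij(\theta-\theta_0)}\qquad(0\le m\le n).
\]
Since $y^{m+1}=(1+\frac\tau4\Lambda)^{-1}(y^m+\tau R^m)$, we have
\[
a\cdot y^n(\theta_0)=\langle y^0,\psi^0\rangle+\tau\sum_{m<n}\langle R^m,\psi^m\rangle .
\]
A geometric series shows that $\tau\sum_{m<n}(1+\tau|j|/4)^{-(n-m)}\le C/(1+|j|)$. Consequently
\[
\tau\sum_{m<n}\|\psi^m\|_\infty+\tau\sum_{m<n}\|\psi^m\|_2^2\le C\ell .
\]
The dyadic block $2^k\le|j|<2^{k+1}$ contributes at most $C2^{3k/2}2^{-k}$ to $\tau\sum_{m<n}\|\psi^m\|_{H^1}$, so this sum is bounded by $Ch^{-1/2}$. Also $|\langle y^0,\psi^0\rangle|\le C\Delta\theta^2h^{-1/2}\le Ch$. Lemma \ref{fiber} now gives
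\[
\|y^n\|_\infty\le Ch+Ch\ell^2+C\ell^{1/2}\Big(\tau\sum_ms_m^2\Big)^{1/2}\le Ch\ell^2 .
\]
By \eqref{bern}, \eqref{trace} and Proposition \ref{L2},
\[
\rho\|P(q^n\circ Z^n)\|_\infty\le C\rho\,\ell^{1/2}\|\nabla q^n\|\le Ch\ell^2 .
\]
These two bounds and \eqref{tail} prove \eqref{mainI}, and Theorem \ref{main} follows.\qed

\appendix
\section{Analysis of the displaced potentials}\label{app}
We prove Lemma \ref{vel} by comparing $z=S[f,Z]$ with $z_0=S[f,X+\kappa\nu]$, whose source lies on a smooth curve. Note that $\|f\|_\infty\le C|f|_*$.

\subsection{Estimates for $z_0$}
Let $|a|\le\kappa/2$. The point $X(\theta)+a$ has distance at least $\kappa/2$ from the curve $X+\kappa\nu$, and at most $3\kappa/2$ from its point with parameter $\theta$. It therefore lies in the region defining $\mathcal N$ at $\theta$, and
\begin{equation}\label{geo}
|X(\theta)+a-(X+\kappa\nu)(\alpha)|\ge c\,d,\qquad d:=|\theta-\alpha|+\kappa .
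\end{equation}
Integrating the bound $|\nabla G|\le C/d$ gives $|\nabla z_0(X+a)|\le C\ell\|f\|_\infty$. On the other hand, \eqref{nt} bounds $\nabla z_0(X+a)$ in $H^1(\Sc)$ by $C\|f\|_{H^1}$. Thus
\begin{equation}\label{z0}
\|\nabla z_0(X+a)\|_\infty\le C|f|_* .
\end{equation}
To compare $z_0\circ X$ with $z_0\circ(X+\kappa\nu)$, integrate along the normal segments and use \eqref{nt}. To compare the latter with $Mf$, use the smooth dependence on $s$ in \eqref{split}. The result is
\begin{equation}\label{z0M}
\|z_0\circ X-Mf\|_{H^j}\le C\kappa\|f\|_{H^j}\qquad(j=0,1).
\end{equation}

\subsection{Estimates for $z$}
Let $[Y]=Y_\kappa(\theta)-Y_\kappa(\alpha)$ and $\mathcal M(\theta)=\sup_\alpha|[Y]|/|\theta-\alpha|$. The Hardy--Littlewood maximal theorem, \eqref{H} and \eqref{moll} give
\begin{equation}\label{incr}
\|\mathcal M\|_2\le C\kappa^{1/2},\qquad|[Y]|\le\min\{\varepsilon_0d,\ (\kappa d)^{1/2},\ \mathcal M(\theta)d\}.
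\end{equation}
We have
\[
\nabla^jz(\hat X(\theta)+a)=\int_\Sc\nabla^jG\big(X(\theta)+a-(X+\kappa\nu)(\alpha)+[Y]\big)f(\alpha)\,d\alpha .
\]
The same integral without $[Y]$ equals $\nabla^jz_0(X(\theta)+a)$. For small $\varepsilon_0$, the lower bound \eqref{geo} survives the addition of $s[Y]$, $0\le s\le1$, with $c/2$ in place of $c$. Hence
\begin{equation}\label{first}
|\nabla^jz(\hat X+a)-\nabla^jz_0(X+a)|\le C\|f\|_\infty\int_\Sc\frac{|[Y]|}{d^{j+1}}\,d\alpha .
\end{equation}
By \eqref{incr}, the integral is at most $C$ for $j=1$, and at most $C\mathcal M/\kappa$ for $j=2$. Put $b(\theta)=\sup_{B_\theta}|\nabla^2z|$. With \eqref{z0} and \eqref{nt} we obtain
\begin{equation}\label{zb}
\sup_{B_\theta}|\nabla z|\le C|f|_*,\qquad\kappa\|b\|_2\le C\big(\kappa^{1/2}\|f\|_\infty+\kappa\|f\|_{H^1}\big).
\end{equation}

Next we show that
\begin{equation}\label{zz0}
\begin{aligned}
\|z\circ\hat X-z_0\circ X\|_2&\le C(\|Y\|_2+\kappa\ell)|f|_*,\\
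\|\nabla z(\hat X)-\nabla z_0(X)\|_2&\le C\kappa^{1/2}|f|_* .
\end{aligned}
\end{equation}
For $j=0,1$, Taylor's formula in $[Y]$ gives
\begin{align*}
\nabla^jz(\hat X)-\nabla^jz_0(X)&=\sum_{i=1}^2\Big(Y_{\kappa,i}\,\partial_i\nabla^jz_0(X)-\partial_i\nabla^jS[Y_{\kappa,i}f,X+\kappa\nu](X)\Big)+Q_j,\\
|Q_j|&\le C\|f\|_\infty\int_\Sc\frac{|[Y]|^2}{d^{j+2}}\,d\alpha .
\end{align*}
For $j=0$, the sum has $L^2$-norm at most $C\|Y\|_2|f|_*$ by \eqref{z0} and \eqref{nt}, while $|Q_0|\le C\kappa\ell\|f\|_\infty$. This is the first bound in \eqref{zz0}.

For $j=1$, the sum has $L^2$-norm at most $C\|Y\|_{H^1}\|f\|_{H^1}$ by \eqref{nt}, and
\[
|Q_1|\le C\|f\|_\infty\mathcal M\,\kappa^{1/2}\int_\Sc d^{-3/2}\,d\alpha\le C\|f\|_\infty\mathcal M .
\]
This gives the second bound with $\|f\|_{H^1}$ in place of $|f|_*$. The same bound with $\ell\|f\|_\infty$ follows directly from \eqref{first} and $|[Y]|\le\mathcal Md$.

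\subsection{Proof of Lemma \ref{vel}}
Fix $\theta\in(\theta_k,\theta_{k+1})$ and subtract from $z$ its affine Taylor polynomial at $\hat X(\theta)$. The operator $I_h\Pi$ reproduces this polynomial.
On $B_\theta$, the gradient of the remainder is at most $C\min\{\kappa b(\theta),|f|_*\}$ by \eqref{zb}. The same is then true for the image of the remainder under $I_h\Pi$ on the segment $[X_k,X_{k+1}]$. Since $(X_{k+1}-X_k)/\Delta\theta=X'(\theta)+Y'(\theta)$, we find
\[
|J\Pi z-z\circ\hat X|\le C\kappa|f|_*,\qquad|(J\Pi z)'-\nabla z(\hat X)X'|\le C\kappa b+C|f|_*|Y'| .
\]
Combining these inequalities with \eqref{zb}, \eqref{zz0}, \eqref{z0M} and \eqref{H} proves \eqref{P2a} and \eqref{P2b}.

For $g\in C^2(\T)^2$, the same two inequalities hold with $\|g\|_{C^2}$ in place of $|f|_*$ and $b$. The assertion for $g$ then follows from $|\nabla^jg(\hat X)-\nabla^jg(X)|\le C\|g\|_{C^2}|Y_\kappa|$ for $j=0,1$.\qed

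\end{document}
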